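\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\def\la{\lambda}
\def\La{\Lambda}
\def\ep{\varepsilon}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\newcommand{\GOI}{{\rm GOI}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Critical Thickness and Topological Dimension of Thick Points of Log-Correlated Gaussian Random Fields in High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the percolation threshold of the thick points of the log-correlated Gaussian field on $\R^N$ to leading order as $N\to\infty$. It is $(1-o(1))\sqrt{2N}$, so there are unbounded curves all of whose points have nearly the largest possible thickness. More generally, the topological dimension of the set of thick points, as a function of the thickness, follows Wigner's semicircle law. For the associated exponential metric with parameter $\xi$, the set-to-set distance exponent turns negative at $\xi\asymp N^{-1/2}$, and is asymptotic to $-\sqrt{2N}$ when $\xi\sqrt N\to\infty$. The proofs write the Hessian of the mollified field as a Gaussian orthogonally invariant (GOI) matrix and use the heat equation to remove its trace.
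\end{abstract}

\noindent{\small{\bf Keywords}: Log-correlated fields; Thick points; Percolation; Topological dimension; Random matrices; GOI; Semicircle law; Exponential metric.}

\noindent{\small{\bf Mathematics Subject Classification}: 60G60, 60G15, 60K35, 15B52, 54F45.}

\section{Introduction}
Log-correlated Gaussian fields are basic objects of probability theory \cite{DRSV}. They appear in multiplicative chaos \cite{Kahane}, in random geometry \cite{DGZ23} and in the physics of disordered landscapes \cite{FLD}. Let $h$ be the log-correlated field on $\R^N$, with covariance $\log(1/|x-y|)$, and let $h_r(x)$ be its average over the sphere of radius $r$ about $x$. The large values of $h$ are recorded by the sets of \emph{thick points}
\begin{equation}\label{Eq:thick}
T_\alpha=\Big\{x\in\R^N:\ \liminf_{r\to0}\frac{h_r(x)}{\log(1/r)}\ge\alpha\Big\}.
\end{equation}
The size of these sets is well understood. They are empty for $\alpha>\sqrt{2N}$ and have Hausdorff dimension $N-\alpha^2/2$ for $0\le\alpha<\sqrt{2N}$; see \cite{Kahane,HMP,CH}. Much less is known about their topology.

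In the plane, Aru, Papon and Powell \cite{APP} proved that the points of any nonzero thickness form a totally disconnected set. Ding, Gwynne and Zhuang \cite{DGZ24} discovered that high dimensions are different: for fixed $\alpha>0$ and large $N$, the set $T_\alpha$ contains an unbounded path. They also showed that the exponential metric of $h$, the analogue of the Liouville quantum gravity metric, has a phase with negative distance exponent when the dimension and the parameter of the metric are large.

These results do not locate either transition. In particular, to our knowledge it has remained open how the \emph{critical thickness}
\[
\alpha_c(N)=\sup\{\alpha:\ T_\alpha \text{ almost surely contains an unbounded path}\}
\]
compares with the maximal thickness $\sqrt{2N}$. Our first goal is to settle this problem. We prove in Theorem \ref{Thm:path} that
\begin{equation}\label{Eq:main1}
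\sqrt{2N}-CN^{3/14}(\log N)^{2/7}\le\alpha_c(N)\le\sqrt{2N}.
\end{equation}
This is the edge case of a law valid at every thickness. Let $\dim$ denote topological (covering) dimension, with $\dim\emptyset=-1$. Theorem \ref{Thm:dim} states that almost surely, for all $\alpha$,
\begin{equation}\label{Eq:main2}
\dim T_\alpha=N\,\Psi\Big(\frac{\alpha}{\sqrt{2N}}\Big)+O\big(N^{2/3}(\log N)^{1/3}\big),\qquad
\Psi(u)=\frac2\pi\int_u^\infty\sqrt{(1-v^2)_+}\,dv.
\end{equation}

The main tool comes from the work of Cheng and Schwartzman \cite{CS} on critical points. Extending Fyodorov \cite{Fyodorov04}, they identified the Hessian of every smooth isotropic Gaussian field as a Gaussian orthogonally invariant (GOI) matrix. They also observed that at the boundary $c=-1/N$ of this family a differential equation, that of Helmholtz, determines the trace. We use the heat equation in the same role. When $h$ is mollified by the heat kernel, the trace of the Hessian cancels against the derivative in scale, and a multiple of a $\GOI(-1/N)$ matrix remains. A point that keeps moving along an eigenvector of this matrix gains thickness at a rate equal to the eigenvalue.

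Climbing along top eigenvectors is Subag's method for optimizing spherical spin glasses \cite{Subag}, and related moves appear in the games of \cite{BR}. That it should reach the maximum here agrees with the physicists' picture of logarithmic landscapes as a borderline case of full replica symmetry breaking; see \cite{FLD}. We move a whole $k$-dimensional complex continuously through infinitely many scales, for which $k+2$ good eigenvectors suffice. Doing the same for $-h$ and applying Alexander duality gives the matching upper bound in \eqref{Eq:main2}.

Our second goal is to locate the negative phase of the exponential metric, in which a path has length $\int e^{\xi h}|dx|$. Theorem \ref{Thm:metric} shows that this phase begins between $\xi=1/\sqrt{2N}$ and $\xi=C/\sqrt N$. It also shows that the set-to-set exponent is $-(1-o(1))\sqrt{2N}$ once $\xi\sqrt N\to\infty$. The length of the path must be controlled for this, and we use random steps whose covariance is a function of the Hessian, as in \cite{JSS}.

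Section \ref{sec:GOI} locates the eigenvalues of traceless GOI matrices. Section \ref{sec:thick} treats thick points and Section \ref{sec:metric} the exponential metric. Remaining questions are collected in Section \ref{sec:discussion}, and a concentration lemma is proved in the Appendix.

\section{The Traceless Part of GOI Matrices}\label{sec:GOI}
Throughout, $N$ exceeds a large absolute constant, and $C$ denotes absolute constants that may change from line to line. Vectors, matrices and tensors carry the Euclidean (Frobenius) inner product and norm $|\cdot|$. For a symmetric matrix $M$, we write $M^\circ=M-(\tr M/N)I_N$ and list the eigenvalues in decreasing order, $\la_1(M)\ge\cdots\ge\la_N(M)$.

\subsection{Reduction to the boundary case $c=-1/N$}
Following \cite{CS}, a centered Gaussian symmetric matrix $M$ is called $\GOI(c)$, where $c\ge-1/N$, if
\begin{equation}\label{Eq:GOI}
\E[M_{ij}M_{kl}]=\tfrac12(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})+c\,\delta_{ij}\delta_{kl}.
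\end{equation}
The family goes back to Mallows \cite{Mallows}. For $c=0$ it is the Gaussian orthogonal ensemble, whose ordered eigenvalues have density proportional to $e^{-V}$, where
\[
V(\la)=\frac12\sum_i\la_i^2-\sum_{i<j}\log(\la_i-\la_j),\qquad \la_1>\cdots>\la_N.
\]

\begin{lemma}\label{Lem:traceless}
If $M$ is $\GOI(c)$, then $M^\circ$ is $\GOI(-1/N)$. Equivalently, $M^\circ$ is a standard Gaussian vector in the space of traceless symmetric matrices.
\end{lemma}
\begin{proof}
Condition \eqref{Eq:GOI} says that $\E\ip MB^2=|B|^2+c(\tr B)^2$ for symmetric $B$. Hence $\E\ip{M^\circ}B^2=\E\ip M{B^\circ}^2=|B^\circ|^2=|B|^2-(\tr B)^2/N$.
\end{proof}

\subsection{Location of the ordered eigenvalues}
Let $z_1>\cdots>z_N$ be the zeros of the Hermite polynomial $H_N$, which solves $H_N''-2xH_N'+2NH_N=0$. The next two lemmas are classical in substance, and we include their short proofs.

\begin{lemma}\label{Lem:rigid}
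If $M$ is $\GOI(c)$, then $\E\sum_j(\la_j(M^\circ)-z_j)^2\le N$.
\end{lemma}
\begin{proof}
By Lemma \ref{Lem:traceless} we may take $c=0$. Since $\sum_jz_j=0$, the vector $\la(M^\circ)-z$ is an orthogonal projection of $\la(M)-z$, so it suffices to bound the latter. The differential equation gives Stieltjes' relation
\[
z_i=\frac{H_N''(z_i)}{2H_N'(z_i)}=\sum_{j\ne i}\frac1{z_i-z_j},
\]
that is, $\nabla V(z)=0$. As $V-|\la|^2/2$ is convex, $|\la-z|^2\le\ip{\la-z}{\nabla V(\la)}$. The right side has mean $N$ by integration by parts, because $e^{-V}$ vanishes on the boundary of its domain.
\end{proof}

Define
\[
\zeta_j=\sqrt{N/(N+2)}\,z_j,\qquad \nu(\alpha)=\#\{j:\zeta_j\ge\alpha\}.
\]

\begin{lemma}\label{Lem:count}
For every $u\in\R$, $|\nu(u\sqrt{2N})-N\Psi(u)|\le C\log N$.
\end{lemma}
\begin{proof}
The function $\psi=H_Ne^{-x^2/2}$ solves $\psi''+q^2\psi=0$ with $q=(2N+1-x^2)^{1/2}$. On $[0,\sqrt{2N}]$ write $q\psi=\rho\sin\varphi$ and $\psi'=\rho\cos\varphi$. Then $\varphi'=q+(q'/2q)\sin2\varphi$, and the zeros of $\psi$ are the points where $\varphi$ crosses $\pi\mathbb Z$, always upward. Here $q$ decreases from $\sqrt{2N+1}$ to $1$, so $\int|q'|/q\le C\log N$. For $0\le u\le1$, the number of zeros in $[0,u\sqrt{2N}]$ is therefore
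\[
\frac1\pi\int_0^{u\sqrt{2N}}q\,dx+O(\log N)=N\Big(\frac12-\Psi(u)\Big)+O(\log N).
\]
Symmetry and monotonicity give the claim for all $u$, with $z_j$ in place of $\zeta_j$. The factor $\sqrt{N/(N+2)}$ changes $N\Psi(u)$ by $O(1)$.
\end{proof}

We shall also use that $\Psi$ is $1$-Lipschitz, that $\Psi(-u)=1-\Psi(u)$, and that
\begin{equation}\label{Eq:edge}
\Psi(1-t)\ge t^{3/2}/3,\qquad 0\le t\le1.
\end{equation}

\section{Thick Points of Log-Correlated Fields on Euclidean Space}\label{sec:thick}
The field $h$ is a random tempered distribution modulo constants \cite{DRSV}. For a Schwartz function $f$ with integral zero, $\ip hf$ is centered Gaussian and
\begin{equation}\label{Eq:spectral}
\E\ip hf^2=\iint f(x)f(y)\log\frac1{|x-y|}\,dx\,dy=\int_0^\infty\!\!\int_{\mathbb S^{N-1}}|\hat f(\rho\theta)|^2\,d\theta\,\frac{d\rho}\rho.
\end{equation}
Here $d\theta$ is the uniform probability measure and $\hat f(\omega)=\int e^{i\ip\omega x}f(x)dx$. We fix the additive constant arbitrarily and take the jointly continuous version of $h_r(x)$.

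Let $X_s$ be the convolution of $h$ with the centered Gaussian density of covariance $e^{-2s}I_N/N$. It is smooth in $(x,s)$ and satisfies the heat equation $\partial_sX_s=-e^{-2s}\Delta X_s/N$. Put
\[
Y^j(x,s)=e^{-js}\nabla^jX_s(x),\quad j\ge1,\qquad W=(Y^2)^\circ.
\]
The heat equation then becomes the identity on which the paper rests:
\begin{equation}\label{Eq:key}
Y^2+(\partial_sX_s)I_N=W.
\end{equation}
The laws of the fields $Y^j$ are invariant under the maps
\begin{equation}\label{Eq:scaling}
(x,s)\mapsto(x_0+e^{-s_0}x,\ s_0+s).
\end{equation}

\begin{lemma}\label{Lem:cov}
For $j$-tensors $B$ and $B'$,
\begin{equation}\label{Eq:var}
\E\ip{Y^j(x,s)}B^2=\frac{\Gamma(j)N^j}2\int\ip B{\theta^{\otimes j}}^2d\theta,
\end{equation}
and the correlation of $\ip{Y^j(x,s)}B$ and $\ip{Y^j(x',s')}{B'}$ is at most $\sech(s-s')$ in absolute value. In particular, $\E|Y^j|^2=\Gamma(j)N^j/2$, and $\sqrt{(N+2)/N}\,Y^2$ is $\GOI(1/2)$.
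\end{lemma}
\begin{proof}
By \eqref{Eq:spectral}, the covariance of the two variables is
\[
\int_0^\infty\!\!\int e^{-j(s+s')}\rho^{2j}e^{-(e^{-2s}+e^{-2s'})\rho^2/(2N)}\cos\big(\rho\ip\theta{x-x'}\big)\ip B{\theta^{\otimes j}}\ip{B'}{\theta^{\otimes j}}\,d\theta\,\frac{d\rho}\rho.
\]
Without the cosine, the radial integral equals $\frac12\Gamma(j)N^j\sech^j(s-s')$. This gives \eqref{Eq:var}, and the Cauchy--Schwarz inequality in $\theta$ gives the correlation bound. The last assertion follows from $\int(\theta^TB\theta)^2d\theta=(2|B|^2+(\tr B)^2)/(N(N+2))$ for symmetric $B$.
\end{proof}

\subsection{Estimates Valid at All Points}
At small scales there are points where the spectrum of $W$ is far from $\zeta$. We show that at no point does this happen too often. Define the following functions of $(x,s)$:
\[
R=|\la(W)-\zeta|,\qquad U=\sup_{|u|=1}e^{-s}|\partial_uW|,\qquad G=\max_{1\le j\le4}|Y^j|,
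\]
where $\partial_u$ is the spatial derivative in direction $u$. Fix $\tau=N^{-10}$ and $\La=2/\tau$. For integers $\ell\ge0$, consider the cells
\[
\mathcal C_\ell(x)=\{(y,s):\ |y-x|\le\La e^{-\ell},\ \ell\le s\le\ell+1\}.
\]
For a function $Z$ of $(x,s)$, let $Z_\ell(x)$ be the supremum of $|Z|$ over $\mathcal C_\ell(x)$, and put
\[
[Z]^2=\sup_{K\subset\R^N\text{ bounded}}\ \limsup_{L\to\infty}\ \sup_{x\in K}\frac1L\sum_{\ell=0}^{L-1}Z_\ell(x)^2.
\]

\begin{proposition}\label{Prop:uniform}
Almost surely,
\[
[R]^2\le CN\log N,\qquad [Y^1]^2\le CN\log N,\qquad [U]^2\le CN^2,\qquad [G]^2\le CN^6.
\]
\end{proposition}
\begin{proof}
We apply Lemma \ref{Lem:conc} of the Appendix, which gives the bound $C(a^2+b^2N\log N)$ in terms of a set $\mathcal B$ of test tensors.

For $R$, let $\mathcal B$ consist of the traceless symmetric matrices of norm one. The Lipschitz condition is the Hoffman--Wielandt inequality $|\la(A)-\la(A')|\le|A-A'|$. Lemmas \ref{Lem:traceless}, \ref{Lem:rigid} and \ref{Lem:cov} allow $a^2=N$ and $b=1$.

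For $|Y^j|$, let $\mathcal B$ be the unit ball. Lemma \ref{Lem:cov} allows $a^2=N$ and $b=1$ when $j=1$, and $a^2=b^2=3N^4$ for all $j\le4$.

For $U$, let $\mathcal B$ consist of the tensors $u\otimes B$ with $|u|=|B|=1$ and $B$ traceless symmetric. If $g$ is a standard Gaussian vector in $\R^N$, then \eqref{Eq:var} gives
\[
\E\ip{Y^3}{u\otimes B}^2\le\E\big[\ip gu^2(g^TBg)^2\big]=2+8|Bu|^2\le10,
\]
so we take $b^2=10$. For fixed $u$, the variable $e^{-s}|\partial_uW|$ has second moment at most $N^2$ and is a $\sqrt{10}$-Lipschitz function of a standard Gaussian vector. Also, $U$ is at most twice the maximum of these variables over a $1/2$-net of the sphere with at most $5^N$ points. Gaussian concentration gives $\E U^2\le CN^2$.
\end{proof}

In limits as $s\to\infty$ or $L\to\infty$, the symbols $O$ and $o$ may depend on $N$ and on the realization of $h$.

\begin{lemma}\label{Lem:sup}
Almost surely, uniformly for $x$ in bounded sets, as $s\to\infty$,
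\[
G(x,s)=O(\sqrt s),\qquad h_{e^{-s}}(x)-X_s(x)=O(\sqrt s),\qquad |X_s(x)|\le(\sqrt{2N}+o(1))s.
\]
Consequently $T_\alpha=\{x:\liminf_{s}X_s(x)/s\ge\alpha\}$, and $T_\alpha=\emptyset$ for $\alpha>\sqrt{2N}$.
\end{lemma}
\begin{proof}
The first bound follows from $[G]<\infty$. The field $h_{e^{-s}}(x)-X_s(x)$ is continuous, centered, Gaussian and invariant under \eqref{Eq:scaling}. By the Borell--TIS inequality \cite[Theorem 2.1.1]{AT}, the supremum of its absolute value over $[0,1]^{N+1}$ has a Gaussian tail. For bounded $K$, the set $K\times[\ell,\ell+1]$ is covered by $O(e^{N\ell})$ images of this cube, so the Borel--Cantelli lemma gives the second bound.

Finally, \eqref{Eq:spectral} gives $\E(X_\ell(x)-X_0(x))^2=\log\cosh\ell\le\ell$. A union bound proves the third claim at $s=\ell$ on an $e^{-\ell}$-net of $K$, and the bound on $G$ extends it to all $(x,s)$.
\end{proof}

See \cite{CH,Ambrose} for more on the independence of $T_\alpha$ from the mollifier. From now on we work on the event that Proposition \ref{Prop:uniform} and Lemma \ref{Lem:sup} hold for both $h$ and $-h$.

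\subsection{Moving Complexes into the Set of Thick Points}
Let $G^*(x,s)$ be the supremum of $G$ over $\{y:|y-x|\le e^{-s}\}\times[s,s+\tau]$.

\begin{lemma}\label{Lem:Taylor}
Let $|v|\le\sqrt{2N}$ and $x'=x+\sqrt{2\tau}\,e^{-s}v$. Then $|x'-x|\le e^{-s}$ and
\[
X_{s+\tau}(x')-X_s(x)=\sqrt{2\tau}\ip{Y^1}v+\tau\Big(v^TY^2v-\frac{\tr Y^2}N\Big)+\mathcal E,\qquad|\mathcal E|\le C\tau N^{-7/2}G^*,
\]
where $Y^1,Y^2,G^*$ are evaluated at $(x,s)$. If $|v|=1$, the expression in parentheses equals $v^TWv$.
\end{lemma}
\begin{proof}
By Taylor's formula, $X_s(x')-X_s(x)$ equals $\sqrt{2\tau}\ip{Y^1}v+\tau v^TY^2v$ up to an error $C\tau^{3/2}|v|^3G^*$. Next, $\partial_sX_s=-\tr Y^2/N$ by \eqref{Eq:key}. The spatial gradient of this function has norm at most $e^sG$, and its derivative in $s$ is at most $3G$ in absolute value. Hence $X_{s+\tau}(x')-X_s(x')$ equals $-\tau\tr Y^2(x,s)/N$ up to an error $\tau(\sqrt{2\tau}|v|+3\tau)G^*$. It remains to note that $\tau^{1/2}N^{3/2}=N^{-7/2}$.
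\end{proof}

Call a sequence $(x_n)$ \emph{admissible} if $|x_{n+1}-x_n|\le e^{-n\tau}$ for all $n$. It converges to a point $x$, and $|x-x_n|\le(1+1/\tau)e^{-n\tau}$. Since $1/\tau$ is an integer,
\begin{equation}\label{Eq:inside}
\{y:|y-x_n|\le e^{-n\tau}\}\times[n\tau,(n+1)\tau]\subset\mathcal C_\ell(x),\qquad \ell=\lfloor n\tau\rfloor.
\end{equation}

By a \emph{$k$-complex} we mean a finite simplicial complex of dimension at most $k$ in some Euclidean space. When $k\ge1$ we also allow the half-line $[0,\infty)$. The next lemma chooses a good direction continuously over a $k$-complex.

\begin{lemma}\label{Lem:select}
Let $P$ be a $k$-complex with $k+2\le N$. Let $A$ and $y$ be locally Lipschitz maps from $P$ to the symmetric $N\times N$ matrices and to $\R^N$, respectively. For every $\delta>0$ there is a locally Lipschitz $v:P\to\mathbb S^{N-1}$ such that, everywhere on $P$,
\[
v^TAv\ge\la_{k+2}(A)-1,\qquad |\ip yv|\le\delta.
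\]
\end{lemma}
\begin{proof}
We first prove a general position statement. Suppose that $\Pi$ is a locally Lipschitz matrix function on $P$ of rank at least $k+1$ everywhere. Then for almost every $w\in\R^N$,
\begin{equation}\label{Eq:generic}
\Pi(p)(y(p)+w)\ne0\quad\text{for all }p\in P.
\end{equation}
Indeed, near any point of a simplex, a fixed $(k+1)\times(k+1)$ submatrix of $\Pi$ is invertible. There the equation $\Pi(p)(y(p)+w)=0$ expresses $k+1$ coordinates of $w$ as a locally Lipschitz function of $p$ and the other $N-k-1$ coordinates. The exceptional $w$ thus lie in countably many Lipschitz images of subsets of $\R^{N-1}$, and form a null set.

Now let $\Pi$ be the positive part of $A-(\la_{k+2}(A)-1)I_N$. It is locally Lipschitz, since taking the positive part is the nearest point projection onto a convex cone. Its rank is at least $k+2$, and every unit vector $v$ in its range satisfies $v^TAv\ge\la_{k+2}(A)-1$.

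By \eqref{Eq:generic}, choose $w$ with $|w|\le\delta$ such that $b=\Pi(y+w)$ never vanishes. The matrix $\Pi'=\Pi(I_N-bb^T/|b|^2)$ has rank at least $k+1$. By \eqref{Eq:generic} with $y=0$, choose $w'$ such that $\Pi'w'$ never vanishes, and set $v=\Pi'w'/|\Pi'w'|$. This vector lies in the range of $\Pi$, and
\[
\ip{\Pi'w'}{y+w}=\ip{(I_N-bb^T/|b|^2)w'}{b}=0.
\]
Therefore $|\ip yv|=|\ip wv|\le\delta$.
\end{proof}

For $1\le m\le N$ put $\Delta_m=C_1\sqrt{N\log N/m}$, where $C_1$ is a sufficiently large absolute constant.

\begin{proposition}\label{Prop:deform}
Almost surely the following holds. Let $k\ge0$ and $m\ge1$ be integers and let $\alpha\in\R$ satisfy
\[
\nu(\alpha+\Delta_m)\ge k+m+1.
\]
Let $P$ be a $k$-complex, and let $f:P\to\R^N$ and $\ep:P\to(0,\infty)$ be locally Lipschitz. Then there is a continuous map $g:P\to T_\alpha$ with $|g-f|\le\ep$.
\end{proposition}
\begin{proof}
Define locally Lipschitz maps $f_n$, starting from $f_0=f$. Given $f_n$, let $v_n$ be provided by Lemma \ref{Lem:select} with $A=W(f_n,n\tau)$, $y=Y^1(f_n,n\tau)$ and $\delta=\sqrt\tau$. Set
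\[
f_{n+1}=f_n+\kappa_n\sqrt{2\tau}\,e^{-n\tau}v_n,\qquad \kappa_n=\min\big\{1,(n\tau-\log(\La/\ep))_+\big\}.
\]
The maps $f_n$ converge uniformly to a continuous $g$. No step is taken while $e^{-n\tau}\ge\ep/\La$, so $|g-f|\le\ep$.

Fix $p\in P$, and write $x_n=f_n(p)$ and $x=g(p)$. The sequence $(x_n)$ is admissible, and $\kappa_n(p)=1$ for all large $n$. By the Cauchy--Schwarz inequality and the hypothesis,
\[
\la_{k+2}(W)\ge\frac1m\sum_{j=k+2}^{k+m+1}\la_j(W)\ge\zeta_{k+m+1}-\frac R{\sqrt m}\ge\alpha+\Delta_m-\frac R{\sqrt m}.
\]
For large $n$ and $\ell=\lfloor n\tau\rfloor$, Lemma \ref{Lem:Taylor} and \eqref{Eq:inside} now give
\[
X_{(n+1)\tau}(x_{n+1})-X_{n\tau}(x_n)\ge\tau\Big(\alpha+\Delta_m-3-\frac{R_\ell(x)}{\sqrt m}-CN^{-7/2}G_\ell(x)\Big).
\]
Sum over $n<L/\tau$, with $L$ an integer, and use Cauchy--Schwarz in $\ell$. We obtain
\[
\liminf_{L\to\infty}\frac{X_L(x_{L/\tau})}L\ge\alpha+\Delta_m-3-\frac{[R]}{\sqrt m}-CN^{-7/2}[G].
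\]
By Proposition \ref{Prop:uniform} and $m\le N$, the right side is at least $\alpha$ if $C_1$ is large. Finally, for $L\le s\le L+1$,
\[
|X_s(x)-X_L(x_{L/\tau})|\le(\La+1)G_L(x)=O(\sqrt L).
\]
Thus $x\in T_\alpha$ by Lemma \ref{Lem:sup}.
\end{proof}

\subsection{The Critical Thickness}
\begin{theorem}\label{Thm:path}
There is an absolute constant $C$ such that for all large $N$ and
\[
\alpha\le\sqrt{2N}-CN^{3/14}(\log N)^{2/7},
\]
the set $T_\alpha$ almost surely contains a continuous curve tending to infinity, and also a continuous curve that is dense in $\R^N$. In particular, \eqref{Eq:main1} holds and $\alpha_c(N)/\sqrt{2N}\to1$.
\end{theorem}
\begin{proof}
Take $m=\lceil N^{4/7}(\log N)^{3/7}\rceil$ and $t=(9m/N)^{2/3}$. By Lemma \ref{Lem:count} and \eqref{Eq:edge},
\[
\nu\big((1-t)\sqrt{2N}\big)\ge3m-C\log N\ge m+2.
\]
So Proposition \ref{Prop:deform} applies with $k=1$ whenever $\alpha\le(1-t)\sqrt{2N}-\Delta_m$. Both $t\sqrt{2N}$ and $\Delta_m$ are at most $CN^{3/14}(\log N)^{2/7}$.

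Let $P=[0,\infty)$ and $\ep(p)=e^{-p}$. For the first curve, let $f$ be a ray. For the second, let $f$ be a polygonal curve that visits every rational point at arbitrarily large times. The upper bound in \eqref{Eq:main1} is part of Lemma \ref{Lem:sup}.
\end{proof}

\subsection{The Topological Dimension}
We use three classical facts about subsets of $\R^N$.
\begin{itemize}
\item[({\bf D1})] Dimension is monotone under inclusion. A countable union of compact sets of dimension at most $q$ has dimension at most $q$ \cite[Chapter III]{HW}.
\item[({\bf D2})] If $E$ is compact and $\dim E<k$, then every continuous map $E\to\R^k$ is a uniform limit of continuous maps that omit the origin \cite[Chapter VI]{HW}.
\item[({\bf D3})] If $E$ is compact and $\dim E=q\ge0$, then the \v Cech group $\check H^q(E,E_0;\mathbb Z)$ is nonzero for some compact $E_0\subset E$ \cite[Chapter VIII]{HW}. By Alexander duality \cite[Section 6.2]{Spanier}, this group is isomorphic to $H_{N-q}(\R^N\setminus E_0,\R^N\setminus E;\mathbb Z)$.
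\end{itemize}

\begin{theorem}\label{Thm:dim}
There is an absolute constant $C$ such that for all large $N$, almost surely, for every $\alpha\in\R$,
\[
\big|\dim T_\alpha-N\Psi(\alpha/\sqrt{2N})\big|\le CN^{2/3}(\log N)^{1/3}.
\]
\end{theorem}
\begin{proof}
We claim that for $1\le m\le N$,
\begin{equation}\label{Eq:twosided}
\nu(\alpha+\Delta_m)-m-1\le\dim T_\alpha\le N-\nu(-\alpha+2\Delta_m)+m.
\end{equation}
By Lemma \ref{Lem:count}, both bounds are within $C(m+\sqrt N\Delta_m+\log N)$ of $N\Psi(\alpha/\sqrt{2N})$. The choice $m=\lceil N^{2/3}(\log N)^{1/3}\rceil$ then proves the theorem.

For the lower bound, let $k=\nu(\alpha+\Delta_m)-m-1$. There is nothing to prove if $k<0$. Otherwise, apply Proposition \ref{Prop:deform} with $P=[-1,1]^k$, $f(p)=(p,0)$ and $\ep=1/4$. The set $E=g(P)\subset T_\alpha$ is compact and nonempty, which settles the case $k=0$. Suppose that $k\ge1$ and $\dim E<k$. By ({\bf D2}), the projection of $E$ to the first $k$ coordinates is within $1/4$ of a continuous map $\pi$ that omits the origin. But $p\mapsto p-\pi(g(p))$ maps $P$ into itself, and at a Brouwer fixed point we have $\pi(g(p))=0$. This contradiction shows that $\dim T_\alpha\ge k$.

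For the upper bound, let $k=\nu(-\alpha+2\Delta_m)-m-1$. We must show that $\dim T_\alpha\le N-k-1$, and may again assume $k\ge0$. The set $T_\alpha$ is covered by the compact sets
\[
E=\{x:\ |x|\le j,\ X_s(x)\ge(\alpha-\Delta_m/2)s\text{ for all }s\ge j\},\qquad j=1,2,\ldots
\]
By ({\bf D1}) it suffices to treat one such $E$. Apply Proposition \ref{Prop:deform} to $-h$ with thickness $-\alpha+\Delta_m$. It shows that every piecewise linear map from a finite $k$-complex is a uniform limit of continuous maps into $\{x:\limsup_sX_s(x)/s\le\alpha-\Delta_m\}$. This set is disjoint from $E$.

Let $E_0\subset E$ be compact and let $i\le k$. Any class in $H_i(\R^N\setminus E_0,\R^N\setminus E)$ is the image of a class of a finite simplicial pair $(P,P_0)$, with $\dim P\le i$, under a piecewise linear map of pairs $f$. Approximate $f$ by a map $g$ that avoids $E$. If the error is smaller than both $\operatorname{dist}(f(P),E_0)$ and $\operatorname{dist}(f(P_0),E)$, the linear homotopy from $f$ to $g$ consists of maps of pairs. Since $g(P)\subset\R^N\setminus E$, the class is zero. By ({\bf D3}), either $E$ is empty or $N-\dim E>k$. This proves \eqref{Eq:twosided}.
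\end{proof}

\begin{example}
For fixed $\alpha$, the set $T_\alpha$ has topological dimension $(1/2+o(1))N$. At half of the maximal thickness, $\alpha=\sqrt{N/2}$, its Hausdorff dimension is $3N/4$, whereas
\[
\frac{\dim T_\alpha}N\to\Psi(1/2)=\frac13-\frac{\sqrt3}{4\pi}\approx0.196.
\]
\end{example}

\section{The Exponential Metric}\label{sec:metric}
For $\xi>0$, let $d_s$ be the infimum of $\int e^{\xi X_s(\gamma(p))}|\gamma'(p)|\,dp$ over piecewise $C^1$ paths $\gamma$ joining the spheres $|x|=1$ and $|x|=2$. The set-to-set distance exponent $Q$, when it exists, is defined by $d_s=e^{-(1-\xi Q)s+o(s)}$; compare \cite{DGZ23,DGZ24}. To avoid the question of existence, put
\[
Q^-(\xi)=\liminf_{s\to\infty}\frac{s+\log d_s}{\xi s},\qquad Q^+(\xi)=\limsup_{s\to\infty}\frac{s+\log d_s}{\xi s}.
\]
The following elementary properties are stated in \cite[Proposition 1.1]{DGZ23} for the point-to-point exponent.

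\begin{lemma}\label{Lem:Q}
Almost surely, $Q^-(\xi)\ge1/\xi-\sqrt{2N}$ for all $\xi>0$, and $Q^+$ is nonincreasing.
\end{lemma}
\begin{proof}
The first claim follows from the bound on $|X_s|$ in Lemma \ref{Lem:sup}. For the second, tile $\R^N$ by cubes of side $e^{-s}$. By Lemma \ref{Lem:sup}, $X_s$ varies by $O(\sqrt s)$ over neighboring cubes near the annulus. Hence $e^sd_s$ is within a factor $e^{O(\sqrt s)}$ of $\min\sum_ie^{\xi X_s(y_i)}$. Here the minimum is over chains of distinct touching cubes that join the two spheres, and the $y_i$ are their centers. For each chain, $(\sum_ie^{\xi X_s(y_i)})^{1/\xi}$ is nonincreasing in $\xi$.
\end{proof}

\begin{theorem}\label{Thm:metric}
For every $\eta\in(0,1/5)$ there are constants $\xi_\eta$ and $N_\eta$ such that for $N\ge N_\eta$, almost surely,
\[
-\sqrt{2N}\le Q^-(\xi)\le Q^+(\xi)\le-(1-5\eta)\sqrt{2N}\qquad\text{for all }\xi\ge\xi_\eta/\sqrt N.
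\]
In particular, for large $N$, both exponents are positive when $\xi<1/\sqrt{2N}$ and negative when $\xi\ge C/\sqrt N$.
\end{theorem}
\begin{proof}
By Lemma \ref{Lem:Q} it suffices to bound $Q^+$ at $\xi=\xi_\eta/\sqrt N$, where $\xi_\eta$ will be chosen at the end. Since $h$ and $-h$ have the same law, we may use the weight $e^{-\xi X_s}$.

\medskip\noindent\emph{Step 1: the covariance of a step.}
Let $m=\lfloor\nu((1-\eta)\sqrt{2N})/2\rfloor$. By Lemma \ref{Lem:count} and \eqref{Eq:edge}, $m\ge\eta^{3/2}N/7$ for large $N$. Choose a smooth $\chi:\R\to[0,1]$ that vanishes below $(1-3\eta)\sqrt{2N}$, equals one above $(1-2\eta)\sqrt{2N}$, and satisfies $|\chi'|\le1/(\eta\sqrt N)$. Define the $N\times2N$ matrix
\[
\sigma(x,s)=\frac{\big(\chi(W),\ \sqrt{\eta m/N}\,I_N\big)}{\sqrt{\tr\chi(W)^2+\eta m}}.
\]
Then $|\sigma|=1$, and we claim that
\begin{gather}
\sigma\sigma^T\le\frac2{\eta m}I_N,\qquad e^{-2s}|\partial_u\sigma|^2\le\frac{U^2|u|^2}{\eta^3Nm},\label{Eq:sigma1}\\
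\tr(W\sigma\sigma^T)\ge\sqrt{2N}\Big(1-4\eta-\frac{R^2}{2\eta^2Nm}\Big).\label{Eq:sigma2}
\end{gather}
The first bound in \eqref{Eq:sigma1} is immediate. For the second, recall that $A\mapsto\chi(A)$ has the same Lipschitz constant as $\chi$ in the Frobenius norm, and that the derivative of $y\mapsto y/|y|$ has operator norm $1/|y|$.

To prove \eqref{Eq:sigma2}, use $\tr W=0$ to get
\[
\tr(W\sigma\sigma^T)\ge(1-3\eta)\sqrt{2N}\,\frac{\tr\chi(W)^2}{\tr\chi(W)^2+\eta m}\ge0.
\]
This suffices if $\tr\chi(W)^2\ge m$. Otherwise, for $m\le j\le2m$, we have $\la_j(W)<(1-2\eta)\sqrt{2N}$ and $\zeta_j\ge(1-\eta)\sqrt{2N}$. Then $R^2\ge2\eta^2Nm$, and the right side of \eqref{Eq:sigma2} is negative.

\medskip\noindent\emph{Step 2: the effect of one step.}
Fix $h$. Let $w$ be uniform on $\{-1,1\}^{2N}$, and write $\E_w$ for expectation over this auxiliary randomness. Given a point $x$ and a tangent vector $u$, put
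\[
x'=x+\sqrt{2\tau}\,e^{-s}\sigma w,\qquad u'=u+\sqrt{2\tau}\,e^{-s}(\partial_u\sigma)w.
\]
The vector $v=\sigma w$ satisfies $|v|\le\sqrt{2N}$ and $\E_w[v^TY^2v]-\tr Y^2/N=\tr(W\sigma\sigma^T)$. By Lemma \ref{Lem:Taylor},
\[
X_{s+\tau}(x')-X_s(x)=\tau\tr(W\sigma\sigma^T)+D_1+D_2+\mathcal E,
\]
where $D_1=\sqrt{2\tau}\ip{\sigma^TY^1}w$ and $D_2=\tau(v^TY^2v-\E_w[v^TY^2v])$. Note that $|v^TY^2v|\le2NG$. Hoeffding's lemma and \eqref{Eq:sigma1} give
\[
\big(\E_we^{-4\xi D_1}\big)^{1/4}\le\exp\Big(\frac{8\tau\xi^2|Y^1|^2}{\eta m}\Big),\qquad
\big(\E_we^{-4\xi D_2}\big)^{1/4}\le\exp\big(8\tau^2\xi^2N^2G^2\big).
\]
Moreover,
\[
\E_w|u'|^2=|u|^2+2\tau e^{-2s}|\partial_u\sigma|^2\le|u|^2\exp\Big(\frac{2\tau U^2}{\eta^3Nm}\Big).
\]
H\"older's inequality with exponents $4,4,2$, together with \eqref{Eq:sigma2}, yields
\begin{equation}\label{Eq:onestep}
\E_w\big[e^{-\xi X_{s+\tau}(x')}|u'|\big]\le e^{-\xi X_s(x)}|u|\exp\big\{\tau\big(\Theta(x,s)-(1-4\eta)\xi\sqrt{2N}\big)\big\},
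\end{equation}
where
\[
\Theta=\frac{U^2}{\eta^3Nm}+\frac{\xi\sqrt{2N}R^2}{2\eta^2Nm}+\frac{8\xi^2|Y^1|^2}{\eta m}+8\tau\xi^2N^2G^2+C\xi N^{-7/2}G^*.
\]

Now average $\Theta$ along an admissible sequence, using \eqref{Eq:inside} and Proposition \ref{Prop:uniform}. The first term contributes at most $C\eta^{-9/2}$. For fixed $\eta$ and $\xi_\eta$, the contribution of each other term tends to zero as $N\to\infty$. So there is an absolute constant $C_2$ such that, for $N$ large in terms of $\eta$ and $\xi_\eta$,
\begin{equation}\label{Eq:Theta}
\tau\sum_{n<L/\tau}\Theta(x_n,n\tau)\le C_2\eta^{-9/2}L
\end{equation}
for all large integers $L$, uniformly over admissible sequences with limit in a fixed bounded set.

\medskip\noindent\emph{Step 3: the path.}
Choose an integer $L_0$ with $\La e^{-L_0}<1/2$, and let $w_n$ be independent copies of $w$. For $0\le p\le3$, put $\gamma_n(p)=(p,0,\ldots,0)$ when $n\le L_0/\tau$, and
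\[
\gamma_{n+1}=\gamma_n+\sqrt{2\tau}\,e^{-n\tau}\sigma(\gamma_n,n\tau)w_n,\qquad n\ge L_0/\tau.
\]
Each $\gamma_n$ is smooth and stays within $1/2$ of the initial segment, so it crosses the annulus. For every $p$ and every realization of $(w_n)$, the sequence $\gamma_n(p)$ is admissible. By \eqref{Eq:onestep},
\[
e^{-\xi X_{n\tau}(\gamma_n(p))}|\gamma_n'(p)|\exp\Big\{(1-4\eta)\xi\sqrt{2N}\,n\tau-\tau\sum_{i<n}\Theta(\gamma_i(p),i\tau)\Big\},\qquad n\ge L_0/\tau,
\]
is a supermartingale, and its initial value is bounded uniformly in $p$. Apply \eqref{Eq:Theta} and integrate over $p$ to get
\[
d_L\le\E_w\int_0^3e^{-\xi X_L(\gamma_{L/\tau})}|\gamma_{L/\tau}'|\,dp\le\exp\big\{\big(C_2\eta^{-9/2}-(1-4\eta)\xi\sqrt{2N}\big)L+O(1)\big\}.
\]
By Lemma \ref{Lem:sup}, $\log d_s=\log d_L+O(\sqrt L)$ for $L\le s\le L+1$. Hence
\[
Q^+(\xi)\le\frac{1+C_2\eta^{-9/2}}\xi-(1-4\eta)\sqrt{2N}.
\]
Taking $\xi_\eta=(1+C_2\eta^{-9/2})/\eta$ completes the proof.
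\end{proof}

\begin{remark}
The exponents do not change if $X_s$ is altered by $o(s)$, uniformly on bounded sets. By Lemma \ref{Lem:sup}, one may for instance use sphere averages. The proof also applies to the distance across a cubical shell.
\end{remark}

\section{Discussion}\label{sec:discussion}
We have read the topology of the thick points off the spectrum of a traceless GOI matrix. The results are asymptotic in $N$, and we do not expect the error terms in \eqref{Eq:main1} and \eqref{Eq:main2} to be optimal. They rely only on Gaussian concentration, and sharper tail bounds for the eigenvalues should improve them. The true order of $\sqrt{2N}-\alpha_c(N)$ is not determined here.

Our theorems concern the one-sided sets \eqref{Eq:thick}. We conjecture that \eqref{Eq:main2} also holds, for $\alpha\ge0$, for the smaller set on which $h_r(x)/\log(1/r)$ converges to $\alpha$. Proposition \ref{Prop:uniform} controls averages over all scales up to a given one, and this is not enough to force convergence.

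The bounds \eqref{Eq:twosided} relate the changes in $\dim T_\alpha$ to the zeros of a Hermite polynomial. This is reminiscent of the numerical observation in \cite{BS} that homological percolation of smooth fields occurs near the zeros of the expected Euler characteristic.

For the exponential metric, Theorem \ref{Thm:metric} leaves open the window in which $\xi\sqrt N$ stays bounded. We expect $\xi Q(\xi)$ to converge there to a function of $\xi\sqrt N$. Finding it would require the optimal balance between thickness and length, which the proof above estimates only up to constants.

\section{Appendix}
The lemma below was used in Proposition \ref{Prop:uniform}. Its proof needs two standard inequalities \cite[Chapters 5 and 8]{Vershynin}, in which $\|\cdot\|_{\psi_2}$ is the sub-Gaussian norm. Gaussian concentration states that a $b$-Lipschitz function $Z$ of a standard Gaussian vector satisfies $\|Z-\E Z\|_{\psi_2}\le Cb$. Dudley's inequality states that a separable process with $\|Z(p)-Z(p')\|_{\psi_2}\le d(p,p')$ satisfies
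\[
\Big\|\sup_{p,p'}|Z(p)-Z(p')|\Big\|_{L^2}\le C\int_0^\infty\sqrt{\log\mathcal N(t)}\,dt,
\]
where $\mathcal N(t)$ is the covering number by $d$-balls of radius $t$.

\begin{lemma}\label{Lem:conc}
Let $1\le j\le4$, and let $\mathcal B$ be a set of $j$-tensors of norm at most one. Let $F\ge0$ be a function on symmetric $j$-tensors such that
\[
|F(y)-F(y')|\le\sup_{B\in\mathcal B}|\ip{y-y'}B|.
\]
Suppose that $\E F(Y^j)^2\le a^2$, and that $\E\ip{Y^j}B^2\le b^2$ for all $B\in\mathcal B$, where $b\ge1$. Then almost surely
\[
[F(Y^j)]^2\le C(a^2+b^2N\log N).
\]
\end{lemma}
\begin{proof}
Write $Z=F(Y^j)$, and let $\mathcal C'_\ell(x)$ be the cell with $2\La$ in place of $\La$.

We first treat one cell. The law of $Z(p)$ does not depend on $p=(x,s)$, so concentration gives $\|Z(p)-Z(p')\|_{\psi_2}\le Cb$. By the heat equation, $|\partial_sY^j|\le j|Y^j|+|Y^{j+2}|$. With Lemma \ref{Lem:cov}, this shows that on $\mathcal C'_0(0)$ the derivative of $Y^j$ in any unit direction of $\R^{N+1}$ has $L^2$ norm at most $CN^3$. The length of a centered Gaussian vector has $\psi_2$ norm at most $C$ times its $L^2$ norm. Hence
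\[
\|Z(p)-Z(p')\|_{\psi_2}\le Cb\min\{1,N^3|p-p'|\},\qquad p,p'\in\mathcal C_0'(0).
\]
For $t\le1$, this cell is covered by $(CN^{13}/t)^{N+1}$ Euclidean balls of radius $tN^{-3}$. Dudley's inequality and the invariance \eqref{Eq:scaling} give, for all $\ell$ and $x$,
\begin{equation}\label{Eq:cell}
\Big\|\sup_{\mathcal C'_\ell(x)}Z\Big\|_{L^2}\le a+Cb\sqrt{N\log N}.
\end{equation}

Next consider
\[
S_L(x)=\Big(\sum_{\ell<L}\sup_{\mathcal C'_\ell(x)}Z^2\Big)^{1/2}.
\]
By \eqref{Eq:cell}, $\E S_L(x)\le\sqrt L\,(a+Cb\sqrt{N\log N})$. We claim that $\|S_L(x)-\E S_L(x)\|_{\psi_2}\le Cb$. By monotone convergence, we may replace each cell by a finite subset. We can then write $\ip{Y^j(p)}B=\ip{\varphi_{p,B}}\omega$, with deterministic vectors $\varphi_{p,B}$ and a finite-dimensional standard Gaussian vector $\omega$. Replacing $\omega$ by $\omega+\omega'$ changes $S_L(x)$ by at most
\[
\sup\Big(\sum_{\ell<L}\ip{\varphi_{p_\ell,B_\ell}}{\omega'}^2\Big)^{1/2},
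\]
where the supremum is over $p_\ell\in\mathcal C'_\ell(x)$ and $B_\ell\in\mathcal B$. By Lemma \ref{Lem:cov}, the Gram matrix of the vectors $\varphi_{p_\ell,B_\ell}$ has entries bounded by $Cb^2e^{-|\ell-\ell'|}$, so its operator norm is at most $Cb^2$. Thus $S_L(x)$ is $Cb$-Lipschitz in $\omega$, and the claim follows.

For a large absolute constant $C$ we therefore have
\[
\P\Big\{S_L(x)>\sqrt L\,\big(a+Cb\sqrt{N\log N}\big)\Big\}\le e^{-2NL}.
\]
A ball $K$ has an $e^{-L}$-net with $O(e^{NL})$ points. By the Borel--Cantelli lemma, almost surely this event occurs at no point of the net once $L$ is large. If $|x-x'|\le e^{-L}$ and $\ell<L$, then $\mathcal C_\ell(x)\subset\mathcal C'_\ell(x')$. This gives the required bound uniformly on $K$, and we let $K$ run through the balls of integer radius about the origin.
\end{proof}

\end{document}
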